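# The Gelfand problem on a convex planar domain has exactly two solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^2$ be any bounded convex domain. We prove that the Dirichlet problem for $-\Delta u=\lambda e^u$ has exactly two solutions for every positive $\lambda$ below the extremal value. Both are nondegenerate, and the whole solution set is one analytic curve with one turning point. We assume no symmetry, no boundary regularity and no bound on the mass $\lambda\int e^u$. The proof uses the correspondence between Liouville's equation and the linear equation $f''+Af=0$, applied to two solutions at once.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a bounded convex domain and let $\lambda>0$. The Gelfand problem is
$$
-\Delta u=\lambda e^u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad u\in C^2(\Omega)\cap C(\overline\Omega).\tag{1}
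$$
Let $\mu_1(u)<\mu_2(u)\le\cdots$ be the Dirichlet eigenvalues of $L_u=-\Delta-\lambda e^u$. There is a number $\lambda^*\in(0,\infty)$ such that (1) has no solution for $\lambda>\lambda^*$, one for $\lambda=\lambda^*$, and at least two for $\lambda<\lambda^*$ [CR]. One of these, $\underline u_\lambda$, is pointwise minimal.

On a disc all solutions are radial [GNN] and explicit, and there are exactly two for $\lambda<\lambda^*$. This fails for general domains [DKM]. It is a long-standing problem to decide which domains have the same bifurcation diagram as the disc; see [Su] and the introduction of [BJ].

### Previous results

To my knowledge, the best known results are the following.

* **Mass at most $8\pi$.** Suzuki [Su], Chang–Chen–Lin [CCL] and Bartolucci–Lin [BL] proved that $\mu_2(u)>0$ when the mass $\rho=\lambda\int_\Omega e^u$ is at most $8\pi$. A domain is *of first kind* if no solution has mass $8\pi$. On such a domain the branch issuing from $(0,0)$ has exactly one turning point, and Bartolucci–Jevnikar [BJ] parametrized it by an energy. These results do not exclude further solutions of larger mass. Also, every convex domain of large isoperimetric ratio fails to be of first kind [BD].
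* **Symmetric domains.** Holzmann–Kielhöfer [HK] showed, under symmetry assumptions, that all solutions lie on one curve parametrized by $\max u$. This does not count the turning points.
* **Small $\lambda$.** On smooth convex domains, blow-up analysis [NS], the absence of multiple bubbles [GT] and local uniqueness [BJLY] give exactly two solutions when $\lambda$ is sufficiently small.

For the Lane–Emden equation $-\Delta u=u^p$, uniqueness on convex planar domains was proved very recently [CLPZZ, BCDT]. Those proofs start from the previously known uniqueness and power concavity of the ground state, and they do not cover (1).

### New results

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be a bounded convex domain and let $0<\lambda<\lambda^*$. Every solution $u\ne\underline u_\lambda$ of (1) satisfies $\mu_1(u)<0<\mu_2(u)$.*

**Theorem 2.** *Let $\Omega\subset\mathbb R^2$ be a bounded convex domain. For each $\lambda\in(0,\lambda^*)$, problem (1) has exactly two solutions $\underline u_\lambda<\overline u_\lambda$. The set of all solutions $(\lambda,u)$ is a single real-analytic curve in $(0,\infty)\times C(\overline\Omega)$. It issues from $(0,0)$, turns exactly once, at $\lambda^*$, and $\|\overline u_\lambda\|_\infty\to\infty$ as $\lambda\to0$.*

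Bartolucci [B] raised the question of which domains of first kind have no solutions besides those of mass below $8\pi$. All convex ones have this property.

**Corollary 3.** *On a bounded convex planar domain, the solutions $(\rho,u)$, $\rho>0$, of the mean field equation $-\Delta u=\rho e^u/\int_\Omega e^u$, $u|_{\partial\Omega}=0$, form a single curve. If there is no solution for $\rho=8\pi$, then there is none for any $\rho\ge8\pi$.*

The next statement was proved for the disc by Fournier–Kraus–Roth [FKR]. Write $f^\#=|f'|/(1+|f|^2)$.

**Corollary 4.** *Let $\Omega$ be bounded and convex, and let $c>0$. Up to rotations of the sphere, the number of locally univalent meromorphic functions on $\Omega$ with $f^\#\to c$ at $\partial\Omega$ is two, one or zero according as $8c^2$ is less than, equal to or greater than $\lambda^*$.*

### Method and credit

The starting point is an idea of Gröhn [Gr, Theorem 5]. If $f_1,f_2$ solve $f''+Af=0$ and have Wronskian $1$, then $U=-\log(f_1/f_2)^\#=\log(|f_1|^2+|f_2|^2)$ satisfies
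$$
U_{z\bar z}=e^{-2U},\qquad A=-U_{zz}-U_z^2.\tag{2}
$$
Gröhn uses $U$ to study the linear equation. We go in the opposite direction. Two ordered solutions of (1) give functions $U<V$ and holomorphic coefficients $A_U,A_V$. We form the map
$$
H=\int(A_U-A_V)\,dz+2\,\frac{(e^U-e^V)_z}{e^U+e^V}.\tag{3}
$$
This map solves a conductivity equation, and convexity of $\Omega$ forces its Jacobian to be nonzero (Section 3). The Jacobian then appears, with the favourable sign, in an identity comparing the second variations at the two solutions (Section 4). So the stability of the minimal solution passes to the other solution on a hyperplane.

The winding argument of Section 3 is of Radó–Kneser–Choquet type; compare [AN]. The identity of Section 4 is in the spirit of Reilly's formula. Two ideas were suggested by [BCDT]. The first is to study the boundary flux $|\nabla u|^2ds$; the function $Y$ below is a potential for the difference of two such fluxes. The second is to approximate a nonsmooth domain while giving up the equation on an interior set.

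## 2. Preliminaries

We identify vectors with complex numbers, so $\xi\cdot\nabla f=\xi f_z+\bar\xi f_{\bar z}$. On a smooth boundary, $n$ is the outer unit normal, $\tau=in$ is the unit tangent, and $k$ is the curvature.

### 2.1. Classical facts

Let $C_0$ be the space of continuous functions on $\overline\Omega$ that vanish on $\partial\Omega$. Since $\Omega$ is convex, its Green operator $\mathcal G$ maps $L^2$ into $H^2\cap H^1_0$ [Gri, Theorem 3.2.1.2], hence compactly into $C_0$. A barrier on a supporting strip gives
$$
|\mathcal Gf|\le\operatorname{diam}(\Omega)\,\|f\|_\infty\operatorname{dist}(\cdot,\partial\Omega).\tag{4}
$$
Solutions of (1) are the fixed points of $u\mapsto\lambda\mathcal Ge^u$ in $C_0$. They are positive and real-analytic in $\Omega$. By (4) and interior estimates, their gradients are bounded. Eigenfunctions of $L_u$ are also real-analytic.

We use three facts from [CR].

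* **(F1)** For $\lambda<\lambda^*$ the minimal solution increases with $\lambda$, and $\mu_1(\underline u_\lambda)>0$. Every other solution is strictly larger in $\Omega$.
* **(F2)** For $\lambda=\lambda^*$ there is exactly one solution $u^*$. Near $(\lambda^*,u^*)$ the solutions form an analytic curve $(\lambda(t),u(t))$ with $\lambda'(0)=0>\lambda''(0)$.
* **(F3)** For $\lambda<\lambda^*$ there is a nonminimal solution.

The usual proofs need no smoothness of $\partial\Omega$, as we briefly recall. Fact (F1) follows from monotone iteration and the maximum principle, since $\underline u_{\lambda'}-\underline u_\lambda$ is a positive strict supersolution of $L_{\underline u_\lambda}$ for $\lambda'>\lambda$.

For (F2), test stability with $e^u-1$ and the equation with $e^{2u}-1$. This gives $\int e^{3u}\le4\int e^{2u}$ on the minimal branch, which therefore converges in $C_0$ to a solution $u^*$. The implicit function theorem forces $\mu_1(u^*)=0$. Testing with the first eigenfunction and using strict convexity of $e^u$ gives uniqueness and the fold.

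Fact (F3) is the mountain pass theorem for $\frac12\int|\nabla u|^2-\lambda\int e^u$ on $H_0^1$. Compactness comes from the Moser–Trudinger inequality.

### 2.2. The linear equation

If $u$ solves (1), then
$$
U=-\tfrac12u+\tfrac12\log(8/\lambda)\tag{5}
$$
satisfies Liouville's equation $U_{z\bar z}=e^{-2U}$. Differentiating shows that $A_U:=-U_{zz}-U_z^2$ is holomorphic. By Liouville's theorem, $e^{-U}=f^\#$ for a locally univalent meromorphic function $f$, unique up to rotations of the sphere. Equivalently, $e^U=|f_1|^2+|f_2|^2$, where $f_1,f_2$ solve $f''+A_Uf=0$ and have Wronskian $1$.

The quadratic form of $L_u$ is
$$
Q_U(\phi)=\int\big(|\nabla\phi|^2-8e^{-2U}\phi^2\big).
$$

For two smooth functions $U<V$ we use the following notation throughout:
$$
\begin{gathered}
w=V-U,\qquad s=V+U,\qquad S=\sinh w,\qquad \kappa=\coth w,\\
D=2e^{-s}\sinh w,\qquad C=2e^{-s}\cosh w=\kappa D,\\
P=w_zs_z,\qquad Z=D-w_zs_{\bar z},\qquad m=s_{zz}-\kappa P,\\
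M=Sm,\qquad J=|Z|^2-|M|^2.
\end{gathered}
$$
Then
$$
D_z=Cw_z-Ds_z,\qquad C_z=Dw_z-Cs_z.\tag{6}
$$
Wherever both $U$ and $V$ solve Liouville's equation,
$$
w_{z\bar z}=-D,\qquad s_{z\bar z}=C,\qquad P_{\bar z}=D_z.\tag{7}
$$

### 2.3. Approximation

**Definition.** Let $G$ be a bounded convex domain with $C^\infty$ boundary and $k>0$, and let $B\Subset G$ be a disc. A pair $U,V\in C^\infty(\overline G)$ is *admissible* if:

1. $U$ and $V$ equal the same constant on $\partial G$;
2. $w>0$ in $G$, and $\partial_nw<0<\partial_ns$ on $\partial G$;
3. $V_{z\bar z}=e^{-2V}$ in $G$, and $E:=U_{z\bar z}-e^{-2U}$ has compact support in $B$.

The error $E$ is needed only for domains that are not smooth and positively curved. On a first reading one may take $G=\Omega$ and $E=0$.

Fix an increasing exhaustion $\Omega_j\Subset\Omega$ by smooth convex domains with $k>0$. The images of concentric discs under a Riemann map will do. Fix also discs $B\Subset B'\Subset\Omega$.

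**Lemma 5.** *Let $u$ solve (1). For large $j$ there are $u_j\in C^\infty(\overline\Omega_j)$ and $\chi_j\in C_c^\infty(B)$ with*
$$
-\Delta u_j=\lambda e^{u_j}+\chi_j\ \text{ in }\Omega_j,\qquad u_j=0\ \text{ on }\partial\Omega_j.
$$
*Here $\chi_j\to0$ in $C^\infty$. Extended by zero, $u_j\to u$ uniformly and in $C^\infty_{\rm loc}(\Omega)$. If $\ker L_u=0$, one can take $\chi_j=0$.*

*Proof.* Let $\mathcal G_j$ be the Green operator of $\Omega_j$, extended by zero. By (4) and the maximum principle, $\mathcal G_j\to\mathcal G$ in the norm of operators $L^\infty(\Omega)\to C_0$.

Let $N=\ker L_u$, and let $N^\perp$ be its $L^2$-orthogonal complement in $C_0$. Fix $0\le\zeta\in C_c^\infty(B)$ with $\zeta\not\equiv0$. The map
$$
N^\perp\times N\to C_0,\qquad(h,\varphi)\mapsto h-\mathcal G(\lambda e^uh+\zeta\varphi)
$$
is Fredholm of index zero. If $(h,\varphi)$ lies in its kernel, then $L_uh=\zeta\varphi$, so $\int\zeta\varphi^2=0$. Analyticity gives $\varphi=0$, and then $h=0$. So the map is invertible.

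The contraction principle now gives solutions $(h_j,\varphi_j)\to0$ of
$$
u+h=\mathcal G_j(\lambda e^{u+h}+\zeta\varphi).
$$
Put $u_j=u+h_j$ and $\chi_j=\zeta\varphi_j$. The remaining claims follow from $\dim N<\infty$ and elliptic regularity. ∎

**Standing setting.** Let $\lambda<\lambda^*$, let $v=\underline u_\lambda$, and let $u>v$ be another solution. Let $u_j$ and $v_j$ be given by Lemma 5, with no error term for $v_j$. Formula (5) turns $u,v,u_j,v_j$ into $U,V,U_j,V_j$. Quantities formed from $(U_j,V_j)$ carry the index $j$. In particular, $E_j=\chi_j/8$.

**Lemma 6.** *For large $j$, the pair $(U_j,V_j)$ is admissible on $\Omega_j$.*

*Proof.* Only condition 2 needs proof. Outside $B$ we have $-\Delta w_j=a_jw_j$, with $a_j$ positive and uniformly bounded. Fix $i$ such that $B\Subset\Omega_i$ and $\Omega\setminus\Omega_i$ has sufficiently small area. For large $j$ we have $w_j>0$ on $\overline\Omega_i$.

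Test the equation with the negative part of $w_j$. Poincaré's inequality on sets of small area gives $w_j\ge0$. Thus $w_j$ is superharmonic outside $B$. The strong maximum principle and Hopf's lemma give $w_j>0$ in $\Omega_j$ and $\partial_nw_j<0$. Hopf's lemma also gives $\partial_nv_j<0$. Hence $\partial_ns_j=-\partial_nv_j-\partial_nw_j>0$. ∎

## 3. A pointwise inequality

The goal of this section is to prove $J>0$. For $|\theta|=1$ put
$$
F_\theta=\bar\theta Z-\theta M.
$$
At a given point, $J=0$ if and only if $F_\theta=0$ for some $\theta$.

Suppose that $U<V$ solve Liouville's equation on a simply connected set. By (2), the holomorphic function $A_U-A_V$ equals $w_{zz}+P$. Hence
$$
Y=\int(A_U-A_V)\,dz-w_z\quad\text{satisfies}\quad Y_z=P,\quad Y_{\bar z}=D.\tag{8}
$$
Put $t=\tanh(w/2)$ and
$$
H=Y-ts_z,\qquad K=t^{-1}s_z-Y.
$$
This $H$ is the map (3). We have $t^{\pm1}=S/(\cosh w\pm1)$, $\frac{d}{dw}t^{\pm1}=\pm1/(\cosh w\pm1)$, and $SC=D\cosh w$. So (7) and (8) give
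$$
\begin{aligned}
H_z&=\frac{-M}{\cosh w+1},&\qquad H_{\bar z}&=\frac{\overline Z}{\cosh w+1},\\
K_z&=\frac{M}{\cosh w-1},& K_{\bar z}&=\frac{\overline Z}{\cosh w-1}.
\end{aligned}\tag{9}
$$
In particular, the Jacobian of $H$ is $-J/(\cosh w+1)^2$. Also $K_z=-t^{-2}H_z$ and $K_{\bar z}=t^{-2}H_{\bar z}$. Equality of the mixed derivatives of $K$ yields
$$
\operatorname{div}(t^{-2}\nabla H)=0.\tag{10}
$$

**Lemma 7.** *Let $U<V$ solve Liouville's equation on a connected open set. Then either $F_\theta\equiv0$, or the zeros of $F_\theta$ are isolated and have positive index.*

*Proof.* Locally, $h=\operatorname{Re}(\theta H)$ is a real-analytic solution of (10). By (9),
$$
2h_z=F_\theta/(\cosh w+1).
$$
Suppose $F_\theta\not\equiv0$ and $F_\theta(z_0)=0$. The lowest homogeneous term of $h-h(z_0)$ at $z_0$ has degree $\ell\ge2$, and it is harmonic by (10). Hence $h_z=a(z-z_0)^{\ell-1}+O(|z-z_0|^\ell)$ with $a\neq0$. ∎

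**Lemma 8.** *Let $(U,V)$ be admissible on $G$. Then $J>0$ at all points of $G$ sufficiently close to $\partial G$.*

*Let $G'$ be a smooth Jordan domain with $B\Subset G'\Subset G$ and $F_\theta\ne0$ on $\partial G'$. Then the winding number of $F_\theta$ along $\partial G'$ is at most $0$. If it equals $0$, then $F_\theta$ has no zero in $G\setminus G'$.*

*Proof.* On $\partial G$ we have $w_z=\frac12\bar n\,\partial_nw$ and $s_z=\frac12\bar n\,\partial_ns$. Therefore, on $\partial G$,
$$
Z=-w_zs_{\bar z}=-\tfrac14\,\partial_nw\,\partial_ns>0,\qquad P=-Z\bar n^2,\qquad s_{z\bar z}=2e^{-s}.\tag{11}
$$
Expanding the definition of $J$ gives
$$
J=D^2-2D\operatorname{Re}(w_zs_{\bar z})+2S\cosh w\,\operatorname{Re}(s_{zz}\overline P)-S^2\big(|s_{zz}|^2+|P|^2\big).
$$
So $J/S$ extends continuously to $\overline G$. By (11), its boundary value is
$$
2Z\big(s_{z\bar z}-\operatorname{Re}(n^2s_{zz})\big)=Z\,\nabla^2s(\tau,\tau)=Z\,k\,\partial_ns>0.
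$$
The last equality holds because $s$ is constant on $\partial G$.

Thus $|M|<|Z|$ and $\operatorname{Re}Z>0$ in an inner collar of $\partial G$. There $F_\theta$ has no zeros. By Rouché's argument, its winding number along inner parallel curves in the collar is $0$. Lemma 7 applies on the connected set $G\setminus\overline B$. The winding number along $\partial G'$ is therefore minus the sum of the positive indices of the zeros in $G\setminus G'$. ∎

**Proposition 9.** *In the standing setting, $J>0$ in $\Omega$, and $J_j>0$ in $\Omega_j$ for all large $j$.*

*Proof.* First we show that $F_\theta\not\equiv0$ in $\Omega$. By (9),
$$
2i\,\big(\operatorname{Im}(\theta K)\big)_z=-F_\theta/(\cosh w-1).
$$
If $F_\theta\equiv0$, then $\operatorname{Im}(\theta K)$ is constant, so
$$
\operatorname{Im}(\theta s_z)=t\,\big(\operatorname{Im}(\theta Y)+\text{const}\big).
$$
By (8), $Y$ has bounded derivatives, so it is bounded. Also $t\le w\le u+v$. With $e=-i\theta$ we obtain $|e\cdot\nabla(u+v)|\le\text{const}\cdot(u+v)$. Then $\log(u+v)$ is Lipschitz on every chord of direction $e$. This is impossible, because $u+v$ vanishes at the endpoints.

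Next suppose that $F_\theta(z_0)=0$. Choose a smooth Jordan domain $G'\Subset\Omega$ that contains $z_0$ and $\overline B$, and whose boundary avoids the zeros of $F_\theta$. By Lemma 7, the winding number of $F_\theta$ along $\partial G'$ is positive. The same then holds for $F_{\theta,j}$ with $j$ large, contradicting Lemma 8. Hence $J$ has no zero in $\Omega$.

It follows that $J_j\ne0$ on $\overline{B'}$ for large $j$. For such $j$, every $F_{\theta,j}$ has no zero in $\overline{B'}$ and has winding number $0$ along $\partial B'$. By Lemma 8 it has no zero in $\Omega_j$. So $J_j$ never vanishes. It is positive near $\partial\Omega_j$, hence everywhere. Letting $j\to\infty$ gives $J\ge0$, and so $J>0$. ∎

## 4. Comparing the two second variations

In this section $(U,V)$ is admissible on $G$. Note that $D$ is positive in $G$ and vanishes exactly to first order on $\partial G$.

A *triple* $X=(\eta,\sigma,y)$ consists of functions in $C^\infty(\overline G)$, where $\eta,\sigma$ are real and vanish on $\partial G$, and $y$ is complex. It should be thought of as a variation of $(w,s,Y)$. Define
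$$
\begin{aligned}
\mathcal E_1(X)&=\sigma_{z\bar z}+C\sigma-D\eta,&\qquad \mathcal C(X)&=y_{\bar z}-C\eta+D\sigma,\\
\mathcal E_2(X)&=\eta_{z\bar z}+C\eta-D\sigma,& \mathcal R(X)&=y_z-s_z\eta_z-w_z\sigma_z.
\end{aligned}
$$
The operators $\mathcal C$ and $\mathcal R$ are the linearizations of the two equations in (8). The bilinear form
$$
\mathcal Q(X,X')=\frac12\int_G\big(\eta'\,\mathcal E_1(X)+\sigma'\,\mathcal E_2(X)\big)
$$
is symmetric. Put $\phi=(\sigma-\eta)/2$ and $\psi=(\sigma+\eta)/2$. Since $C+D=2e^{-2U}$ and $C-D=2e^{-2V}$,
$$
\mathcal Q(X,X)=\int_G\Big(-\operatorname{Re}(\eta_z\sigma_{\bar z})+C\eta\sigma-\frac D2(\eta^2+\sigma^2)\Big)=\frac{Q_U(\phi)-Q_V(\psi)}4.\tag{12}
$$

We use two kinds of triples. Let $\xi\in C^\infty(\overline G,\mathbb C)$ be tangent to $\partial G$. Let $\alpha\in C^\infty(\overline G,\mathbb R)$ vanish on $\partial G$ together with its gradient. Put $q=|s_z|^2/D$ and
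$$
X_\xi=(\xi\cdot\nabla w,\ \xi\cdot\nabla s,\ P\xi+D\bar\xi),\qquad X_\alpha=(\alpha,\ q\alpha,\ s_z\alpha).
$$
Both are triples, because $\alpha/D$ is smooth on $\overline G$ and vanishes on $\partial G$.

**Proposition 10.** *If $X=X_\xi+X_\alpha$ satisfies $\mathcal C(X)=0$, then*
$$
\mathcal Q(X,X)=\int_G\left(\frac{|Z\xi_{\bar z}+\alpha\bar m|^2}{D}+\frac{J\alpha^2}{2DS^2}\right)+\frac12\int_{\partial G}kZ|\xi|^2+\mathrm{Err},\tag{13}
$$
*where*
$$
|\mathrm{Err}|\le c_0\,\|E\|_{C^1(B)}\big(\|\xi\|_{H^1(B)}^2+\|\alpha\|_{H^1(B)}^2\big).\tag{14}
$$
*The constant $c_0$ depends only on upper bounds for the $C^3(B)$ norms of $U,V$ and a positive lower bound for $w$ on $B$.*

*Proof.* In Steps 1–4 we assume $E=0$.

**Step 1: pointwise formulas.** For every triple $X'$, equations (6) and (7) give
$$
\mathcal C(X')_z-\mathcal R(X')_{\bar z}=w_z\,\mathcal E_1(X')+s_z\,\mathcal E_2(X').\tag{15}
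$$
They also give
$$
\mathcal C(X_\xi)=P\xi_{\bar z}+D\,\overline{\xi_z},\qquad
\mathcal R(X_\xi)=-P\xi_z+\big(D-2\operatorname{Re}(w_zs_{\bar z})\big)\overline{\xi_{\bar z}},\tag{16}
$$
$$
\gamma:=\mathcal C(X_\alpha)=s_z(\alpha_{\bar z}+s_{\bar z}\alpha),\qquad
\mathcal R(X_\alpha)=s_{zz}\alpha-w_z(q\alpha)_z.\tag{17}
$$
Differentiating $Dq=|s_z|^2$, we find
$$
g:=q_z-qs_z=\frac{m\,s_{\bar z}}D+\kappa s_z.\tag{18}
$$
Let $\mathcal T=D\mathcal R+P\,\overline{\mathcal C}$. Since $|Z|^2=D^2-2D\operatorname{Re}(w_zs_{\bar z})+|P|^2$, equations (16)–(18) yield
$$
\mathcal T(X_\xi)=|Z|^2\,\overline{\xi_{\bar z}},\qquad
\mathcal T(X_\alpha)=\alpha D(s_{zz}-w_zg)=\alpha Zm.\tag{19}
$$
The hypothesis $\mathcal C(X)=0$ reads
$$
D\,\overline{\xi_z}=-P\xi_{\bar z}-\gamma.\tag{20}
$$
On $\partial G$ we have $D=\gamma=0$ and $P\ne0$. Hence $\xi_{\bar z}=0$ on $\partial G$. In particular, all integrands in (13) are bounded.

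**Step 2: the term $\mathcal Q(X_\alpha,X_\alpha)$.** By (17), $|\gamma|^2/D=q|\alpha_z+s_z\alpha|^2$. Using (12) and integrating by parts,
$$
\begin{aligned}
\mathcal Q(X_\alpha,X_\alpha)+\int_G\frac{|\gamma|^2}D
&=\int_G\Big(\tfrac12\operatorname{Re}\big[(\alpha^2)_z(2qs_{\bar z}-q_{\bar z})\big]+\big(Cq-\tfrac12D+\tfrac12q|s_z|^2\big)\alpha^2\Big)\\
&=\frac12\int_G\alpha^2\,\Theta,
\end{aligned}
$$
where
$$
\Theta=q_{z\bar z}-2\operatorname{Re}(q_zs_{\bar z})+q|s_z|^2-D=(\partial_{\bar z}-s_{\bar z})g+Cq-D.
$$
There is no boundary term, because $\alpha^2=O(D^4)$ and $|q|+|\nabla q|=O(D^{-2})$.

We have $\kappa_{\bar z}=-w_{\bar z}/S^2$ and $\kappa C-D=D/S^2$. With (6) and (7) this gives
$$
m_{\bar z}=C_z-\kappa D_z+\frac{w_{\bar z}P}{S^2}=-\frac{w_z\overline Z}{S^2},\qquad
(\partial_{\bar z}-s_{\bar z})\frac{s_{\bar z}}D=\frac{\bar m}D.
$$
Insert (18) into $\Theta$ and use $Cq=\kappa|s_z|^2$:
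$$
\Theta=\frac{|m|^2}D-\frac{w_zs_{\bar z}\overline Z}{DS^2}+\frac{D-w_{\bar z}s_z}{S^2}
=\frac{|m|^2}D+\frac{|Z|^2}{DS^2}.
$$
Therefore
$$
\mathcal Q(X_\alpha,X_\alpha)=\int_G\left(\frac{\alpha^2}{2D}\Big(|m|^2+\frac{|Z|^2}{S^2}\Big)-\frac{|\gamma|^2}D\right).\tag{21}
$$

**Step 3: the remaining terms.** Let $X'=X_\xi+2X_\alpha$ and $R=\mathcal R(X')$. By symmetry,
$$
\mathcal Q(X,X)=\mathcal Q(X',X_\xi)+\mathcal Q(X_\alpha,X_\alpha).
$$
We have $\mathcal C(X')=\gamma$. By (15) and the divergence theorem,
$$
\begin{aligned}
\mathcal Q(X',X_\xi)&=\operatorname{Re}\int_G\xi\,(\gamma_z-R_{\bar z})\\
&=\operatorname{Re}\int_G(\xi_{\bar z}R-\xi_z\gamma)-\frac12\operatorname{Re}\int_{\partial G}\xi nR.
\end{aligned}\tag{22}
$$
By (19) and (20),
$$
DR=|Z|^2\,\overline{\xi_{\bar z}}+2\alpha Zm-P\bar\gamma,\qquad
-D\xi_z=\overline{P\xi_{\bar z}}+\bar\gamma.
$$
When these are substituted, the terms containing $P$ cancel in the real part. We get
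$$
D\operatorname{Re}(\xi_{\bar z}R-\xi_z\gamma)=|Z\xi_{\bar z}+\alpha\bar m|^2-\alpha^2|m|^2+|\gamma|^2.\tag{23}
$$
Equations (21)–(23) produce the area integral in (13).

**Step 4: the boundary term.** On $\partial G$ write $\xi=\beta\tau$ with $\beta$ real. Since $\xi_{\bar z}=0$ there, differentiation with respect to arc length gives $\xi_z=\beta'+ik\beta$.

Both $w$ and $q\alpha$ vanish on $\partial G$, so $w_z(q\alpha)_z$ is a real multiple of $\bar n^2$. By (11), (16) and (17), we have $R=\bar n^2(Z\xi_z+r)$ with $r$ real. Hence
$$
-\operatorname{Re}(\xi nR)=-\operatorname{Re}\big(i\beta(Z\xi_z+r)\big)=kZ\beta^2.
$$
This proves (13) with $\mathrm{Err}=0$.

**Step 5: general $E$.** Now (7) is replaced by
$$
w_{z\bar z}=-D-E,\qquad s_{z\bar z}=C+E,\qquad P_{\bar z}=D_z+(w_z-s_z)E.
$$
The formulas above change as follows.

* The right side of (15) gains $E(\eta'-\sigma')_z$.
* The two formulas in (16) gain $(w_z-s_z)E\xi$ and $-(w_z-s_z)E\bar\xi$, respectively.
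* The formula for $\gamma$ gains $E\alpha$, and the formula for $g$ gains $s_zE/D$.
* The coefficient of $\alpha^2$ in Step 2 changes by $O(|E|+|\nabla E|)$.

These changes are supported in $B$, so the boundary terms are unaffected. Each resulting extra integrand is bounded by a constant times
$$
(|E|+|\nabla E|)\,(|\xi|+|\nabla\xi|+|\alpha|+|\nabla\alpha|)^2.
$$
This gives (14). ∎

The next lemma shows that the identity applies to every $\phi$ in a hyperplane. Put $\Lambda=D+|s_z|^2$, which is positive on $\overline G$.

**Lemma 11.** *Suppose $J>0$ in $G$. There is a linear functional $\ell$ on $C_c^\infty(G)$ with the following property. If $\ell(\phi)=0$, then there is a triple $X=(\eta,\sigma,y)=X_\xi+X_\alpha$ with $\mathcal C(X)=0$ and $\sigma-\eta=2\phi$.*

*Proof.* Consider the Neumann problem for a real function $\Psi$:
$$
\Delta\Psi-\frac{2(C-D)}\Lambda\,\nabla s\cdot\nabla\Psi=-\frac{8D(C+|s_z|^2)}\Lambda\,\phi\ \text{ in }G,\qquad\partial_n\Psi=0\ \text{ on }\partial G.\tag{24}
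$$
Its coefficients are smooth on $\overline G$, so it is Fredholm of index zero. By the maximum principle and Hopf's lemma, its kernel consists of the constants. Hence it has a solution $\Psi\in C^\infty(\overline G)$ under one linear condition $\ell(\phi)=0$.

The function $Z$ has no zero on $\overline G$, by $J>0$ and (11). Define
$$
\begin{gathered}
y=\Psi_z,\qquad \eta=\frac{\frac12\nabla s\cdot\nabla\Psi-2D\phi}\Lambda,\qquad\sigma=\eta+2\phi,\\
\xi=\frac{\bar y-s_{\bar z}\eta}Z,\qquad\alpha=\eta-\xi\cdot\nabla w.
\end{gathered}\tag{25}
$$
Equation (24) says exactly that $\mathcal C(X)=0$.

We check that $X=X_\xi+X_\alpha$ in $G$. The first components agree by the definition of $\alpha$. The third components agree because
$$
P\xi+D\bar\xi+s_z\alpha=\overline{Z\xi}+s_z\eta=y.
$$
Each of $X$, $X_\xi$ and $X_\alpha$ satisfies the linear relation
$$
D\sigma+|s_z|^2\eta=2\operatorname{Re}(s_{\bar z}y),
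$$
so the second components agree as well.

On $\partial G$ the Neumann condition gives $\eta=\sigma=0$. There $\xi=\nabla\Psi/(2Z)$ is tangent, since $Z$ is real. Thus $q\alpha=\sigma-\xi\cdot\nabla s$ is smooth on $\overline G$ and vanishes on $\partial G$. Since $s_z\ne0$ near $\partial G$, the function $\alpha=D\cdot(q\alpha)/|s_z|^2$ vanishes on $\partial G$ together with its gradient. ∎

## 5. Proof of Theorem 1

We work in the standing setting. Since
$$
-\Delta(u-v)=\lambda(e^u-e^v)<\lambda e^u(u-v),
$$
we have $Q_U(u-v)<0$. Hence $\mu_1(u)<0$.

Suppose that $\mu_2(u)\le0$. Let $\varphi_1,\varphi_2$ be orthonormal eigenfunctions for $\mu_1,\mu_2$. Choose $\varphi_{i,j}\in C_c^\infty(\Omega_j)$ converging to $\varphi_i$ in $H_0^1(\Omega)$.

By Lemma 6 and Proposition 9, Lemma 11 applies on $\Omega_j$ for large $j$. Choose $\phi_j=a_j\varphi_{1,j}+b_j\varphi_{2,j}$ with $a_j^2+b_j^2=1$ and $\ell_j(\phi_j)=0$. Along a subsequence, $\phi_j$ converges in $H_0^1(\Omega)$ to a nonzero combination $\phi_\infty$ of $\varphi_1$ and $\varphi_2$. Therefore
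$$
Q_{U_j}(\phi_j)\to Q_U(\phi_\infty)\le0.\tag{26}
$$

Let $\Psi_j,\eta_j,\sigma_j,\xi_j,\alpha_j$ be given by (24) and (25), and let $\psi_j=(\sigma_j+\eta_j)/2$. Then
$$
\phi_j=\xi_j\cdot\nabla U_j+\tfrac12(q_j-1)\alpha_j,\qquad
\psi_j=\xi_j\cdot\nabla V_j+\tfrac12(q_j+1)\alpha_j.\tag{27}
$$
Let $I_j$ be the sum of $\frac14Q_{V_j}(\psi_j)$ and the area integral in (13). The boundary term in (13) is nonnegative, so (12) gives
$$
I_j\le\tfrac14Q_{U_j}(\phi_j)+|\mathrm{Err}_j|.\tag{28}
$$

Below, $\|\cdot\|$ is the norm of $L^2(B')$, and the constants in $\lesssim$ do not depend on $j$. On $\overline{B'}$ all coefficients converge smoothly, and $D_j$, $|Z_j|$ and $J_j$ are bounded away from zero.

**Control of $\alpha_j$, $(\xi_j)_{\bar z}$ and $\psi_j$.** We have $\mu_1(v)>0$, $v_j\to v$ uniformly, and $\psi_j\in H_0^1(\Omega_j)\subset H^1_0(\Omega)$. Hence $\|\psi_j\|^2\lesssim Q_{V_j}(\psi_j)$. Both terms of the area integrand in (13) are nonnegative on $\Omega_j$. So $I_j\ge0$, and
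$$
\|\alpha_j\|+\|(\xi_j)_{\bar z}\|+\|\psi_j\|\lesssim I_j^{1/2}.\tag{29}
$$

**Control of $\xi_j$.** Equation (20), with the extra terms from Step 5, expresses $(\xi_j)_z$ through $(\xi_j)_{\bar z}$, $\alpha_j$, $\nabla\alpha_j$ and $E_j\xi_j$. Thus
$$
\|\nabla\xi_j\|_{H^{-1}(B')}\lesssim I_j^{1/2}+o(1)\|\xi_j\|.
$$
Nečas' inequality [Te, Chapter I, Proposition 1.2] states that $\|f-f^0\|\lesssim\|\nabla f\|_{H^{-1}(B')}$, where $f^0$ is the mean of $f$ over $B'$. Combining it with (29) and the second formula in (27), we get
$$
\|\xi_j-\xi_j^0\|+\|\xi_j^0\cdot\nabla V_j\|\lesssim I_j^{1/2}+o(1)\|\xi_j\|.
$$
No directional derivative of $V$ vanishes identically on $B'$. Otherwise, by analyticity, $v$ would be constant on all chords of that direction, and hence zero. It follows that $|\xi_j^0|\lesssim\|\xi_j^0\cdot\nabla V_j\|$ for large $j$. Absorbing the $o(1)$ term and using (27), we obtain
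$$
\|\xi_j\|+\|\phi_j\|\lesssim I_j^{1/2}.\tag{30}
$$

**The error term.** Since $(\Psi_j)_z=P_j\xi_j+D_j\bar\xi_j+(s_j)_z\alpha_j$, we have $\|\nabla\Psi_j\|\lesssim I_j^{1/2}$. The interior $H^2$ estimate for (24) then gives $\|\nabla\Psi_j\|_{H^1(B)}\lesssim I_j^{1/2}$. The functions $\phi_j$ are bounded in $H^1$, so (25) yields
$$
\|\xi_j\|_{H^1(B)}+\|\alpha_j\|_{H^1(B)}\lesssim I_j^{1/2}+1.
$$
By (14), $|\mathrm{Err}_j|\le o(1)(I_j+1)$.

Now (26) and (28) force $I_j\to0$. By (30), $\phi_\infty=0$ on $B'$. Since $\phi_\infty$ is real-analytic, it vanishes identically. This contradiction proves $\mu_2(u)>0$. ∎

## 6. Proof of Theorem 2 and the corollaries

**Smooth domains with $k>0$.** We first need an a priori bound. It follows from the Wronskian argument of Steinmetz [St], also used in [Gr].

Let $u$ solve (1), and write $e^U=|f_1|^2+|f_2|^2$ as in Section 2.2. Since $u\ge0$, we have $e^U\le\sqrt{8/\lambda}$. Let $d$ be the distance to $\partial\Omega$. Cauchy's estimate for the vector $(f_1,f_2)$ gives
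$$
1=|f_1f_2'-f_1'f_2|^2\le e^U\big(|f_1'|^2+|f_2'|^2\big)\le e^U\sqrt{8/\lambda}\;d^{-2}.
$$
By (5), this says $e^{u/2}\le8/(\lambda d^2)$.

The moving plane method [GNN, FLN] gives $\delta>0$, depending only on $\Omega$, such that no solution has a critical point within distance $\delta$ of $\partial\Omega$. Hence
$$
\max_\Omega u\le2\log\frac8{\lambda\delta^2}.
$$

Fix $\lambda<\lambda^*$. All solutions with parameter in $[\lambda,\lambda^*+1]$ lie in one open ball of $C_0$, and there is none for the parameter $\lambda^*+1$. So the Leray–Schauder degree of $u\mapsto u-\lambda\mathcal Ge^u$ on this ball is $0$.

By (F1) and Theorem 1, all solutions are nondegenerate, so there are finitely many. The minimal solution has Morse index $0$ and local degree $+1$. Every other solution has Morse index $1$ and local degree $-1$. Hence there is exactly one nonminimal solution. Together with (F2), this shows that such a domain has at most two solutions for every $\lambda>0$.

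**General convex domains.** Let $\lambda<\lambda^*$. By (F3) there are at least two solutions, and by (F1) and Theorem 1 all solutions are nondegenerate. If there were three, Lemma 5 with $\chi_j=0$ would give three distinct solutions on $\Omega_j$ for large $j$. This contradicts the previous case.

**The solution curve.** The two solutions are distinguished by the sign of $\mu_1$. By the implicit function theorem, each depends analytically on $\lambda\in(0,\lambda^*)$. The curve in (F2) contains two solutions for each $\lambda$ slightly below $\lambda^*$, so it joins the two branches.

As $\lambda\to0$, the minimal solutions stay bounded, so $\underline u_\lambda=\lambda\mathcal Ge^{\underline u_\lambda}\to0$. If $\overline u_\lambda$ stayed bounded along a sequence $\lambda\to0$, then $\mu_1(\overline u_\lambda)$ would become positive, contrary to Theorem 1. This proves Theorem 2. ∎

*Proof of Corollary 3.* The map $(\lambda,u)\mapsto(\lambda\int_\Omega e^u,u)$ is a homeomorphism from the solution set of (1) onto that of the mean field equation. By Theorem 2, the values of $\rho$ therefore form an interval with infimum $0$. If this interval omits $8\pi$, it lies in $(0,8\pi)$. ∎

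*Proof of Corollary 4.* By Liouville's theorem, $f\mapsto u=2\log(f^\#/c)$ is a bijection from the functions in question, modulo rotations, onto the solutions of (1) with $\lambda=8c^2$. Apply Theorem 2 and (F2). ∎
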